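\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\cri}{\mathsf{cr}}
\newcommand{\mal}{\overline{\alpha}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\CP}{\mathbb{C}P}
\newcommand{\eps}{\varepsilon}
\title{Uniform resonance for loop homology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $M$ be a closed $n$-manifold with finite fundamental group, and let $G$ be a field over which the cohomology algebra of the universal cover has one generator. For every Finsler metric of reversibility $\lambda$ we find $\mal>0$ such that $|\deg X-\mal\,\cri(X)|\le 26(1+\lambda)n^2$ for all nontrivial classes $X$ on the free loop space, where $\cri(X)$ is the critical level. This extends the resonance theorem of Hingston and Rademacher to all compact rank one symmetric spaces and all fields, with one error bound for all Riemannian metrics. We also obtain a uniform filling estimate. The order $n^2$ is optimal, and in characteristic zero the two estimates characterize these manifolds among simply connected ones. On spheres of dimension at least six the number $\mal$ can depend on the field, so that resonance fails over $\Z$. It also fails for equivariant homology.
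\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and Statement of Results}

Let $M$ be a closed connected manifold of dimension $n\ge2$ with a Riemannian or Finsler metric $g$. The \emph{reversibility} of $g$ is $\lambda=\max\{\|-v\|:\|v\|=1\}$; it equals $1$ in the Riemannian case. We write $\Lambda=\Lambda M$ for the space of free $H^1$-loops, $\Lambda^0$ for the constant loops, and $\Lambda^{<t}$ for the loops of length less than $t$. For a coefficient group $G$, the \emph{critical levels} of nontrivial classes $X\in H_d(\Lambda;G)$ and $x\in H^d(\Lambda;G)$ are
\begin{align*}
\cri(X)&=\inf\{t: X\text{ comes from }H_d(\Lambda^{<t};G)\},\\
\cri(x)&=\sup\{t: x\text{ vanishes on }\Lambda^{<t}\}.
\end{align*}
Filtering by the square root of the energy gives the same numbers (Section~\ref{sec:appendix}).

Hingston and Rademacher~\cite{HR} proved that for $M=S^n$, $n>2$, and a field $G$, there is a \emph{global mean frequency} $\mal>0$ for which $\deg X-\mal\,\cri(X)$ is bounded. Their bound depends on the metric. Call $M$ \emph{$G$-monogenic} if $\pi_1(M)$ is finite and the cohomology algebra of the universal cover over $G$ is generated by one element. Compact rank one symmetric spaces and spherical space forms are $G$-monogenic for every field $G$.

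\begin{theorem}\label{thm:resonance}
{\sc(Uniform Resonance Theorem)} Let $G$ be a field and $M$ a $G$-monogenic manifold. Let $g$ be a Riemannian or Finsler metric on $M$, and put
\[
C=26(1+\lambda)\,n^2 .
\]
There is a number $\mal=\mal_{g,G}>0$ with the following properties.
\begin{itemize}
\item[(a)] Every nontrivial homology or cohomology class $X$ on $\Lambda$ with coefficients in $G$ satisfies
\[
|\deg X-\mal\,\cri(X)|\le C .
\]
\item[(b)] For all $d$ and $t$, every class in the kernel of $H_d(\Lambda^{<t};G)\to H_d(\Lambda;G)$ vanishes in $H_d(\Lambda^{<t+2C/\mal};G)$.
\end{itemize}
\end{theorem}

Property (a) determines $\mal$ whenever $\Lambda$ has homology in infinitely many degrees. In particular, on spheres $\mal$ is the global mean frequency of~\cite{HR}.

Two recent papers go beyond spheres. Cieliebak, Oancea and Shelukhin~\cite{COS} prove resonance for $\CP^m$, $\mathbb HP^m$ and the Cayley plane when the Euler characteristic is prime and equals $\operatorname{char}G$. They also treat $S^2$ in characteristic different from $2$, and finite quotients with suitable local coefficients. Their results cover general Reeb flows, which we do not consider. Chen, Deng and Zhang~\cite{CDZ}, building on the preprint~\cite{OA} about spheres, obtain estimates of types (a) and (b) for Riemannian metrics on the simply connected rank one symmetric spaces, with $G=\F_2$. In both papers the constants depend on the metric. Theorem~\ref{thm:resonance} has no restriction on the field; for example, rational resonance on $\CP^2$ is not covered by these papers. Its constant depends only on $n$ and $\lambda$.

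For metrics with finitely many closed geodesics the error in (a) is at most $n$ in high degrees~\cite{HR}. No linear bound holds for all metrics and degrees, and the hypothesis on $M$ cannot be relaxed in characteristic zero:

\begin{theorem}\label{thm:optimal}
{\sc(Optimality Theorem)}
\begin{itemize}
\item[(a)] Let $M=\CP^m$, $n=2m\ge4$, and $G=\Q$. The supremum of $\deg X-\mal\,\cri(X)$ over all Riemannian metrics and all nontrivial $X$ is at least $\frac12n^2-2n+1$.
\item[(b)] Let $M$ be closed and simply connected, and let $\operatorname{char}G=0$. Suppose there is a constant $C$ such that every Riemannian metric on $M$ admits a number $\mal>0$ with properties (a) and (b) of Theorem~\ref{thm:resonance}. Then $M$ is $G$-monogenic.
\end{itemize}
\end{theorem}

One would also like to dispense with the assumption that $G$ is a field. For integer coefficients on a sphere, the Interval Theorem of~\cite{HR} confines the limit points of $\cri(X)/\deg X$ to an interval with endpoints $\mu^\pm/(2n-2)$. It is left open there whether $\mu^-\ne\mu^+$ can occur. It can.

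\begin{theorem}\label{thm:coefficients}
{\sc(Coefficient Theorem)} Let $n\ge6$, let $\ell$ be a prime, and let $\eta>0$. There is a Riemannian metric $g$ on $S^n$ such that, for all fields $G$,
\[
\mal_{g,G}\le\tfrac23(n-1)\ \text{ if }\operatorname{char}G=\ell,\qquad
\mal_{g,G}\ge(1-\eta)(n-1)\ \text{ otherwise.}
\]
\end{theorem}

\begin{corollary}\label{cor:integers}
For $n\ge6$ there is a Riemannian metric on $S^n$ with $\mu^-\ne\mu^+$, for which $\deg X/\cri(X)$ has no limit as $\deg X\to\infty$ in $H_*(\Lambda;\Z)$. In infinitely many degrees there are a nontorsion class $X$ and an integer $j\neq0$ with $\cri(jX)<\cri(X)$.
\end{corollary}

The last assertion answers Hingston's question in the form given in~\cite[Question~4.3.2]{KaS}, where a Hamiltonian analogue is settled. Another extension proposed in~\cite{HR} is a resonance theorem for equivariant homology. For the full equivariant homology this is false as well.

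\begin{theorem}\label{thm:equivariant}
{\sc(Equivariant Theorem)} Let $n\ge3$. On a sufficiently thin prolate ellipsoid of revolution of dimension $n$, the quotient $\deg Y/\cri(Y)$ has no limit as $Y$ ranges over the nontrivial classes in $H^{S^1}_*(\Lambda,\Lambda^0;\Q)$ and $\deg Y\to\infty$.
\end{theorem}

\smallskip
{\sc Organization of the paper}
\smallskip

Section~\ref{sec:discussion} describes the method and its sources. Section~\ref{sec:thickening} translates the length filtration into sheaf theory, and Section~\ref{sec:mean} constructs $\mal$. Section~\ref{sec:short} contains the estimate that makes the constants independent of the metric. Theorem~\ref{thm:resonance} is proved in Section~\ref{sec:proof}, and the remaining results in Sections~\ref{sec:optimal} and~\ref{sec:examples}. Appendix~A (Section~\ref{sec:appendix}) records the facts about geodesic polygons that we use.

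\section{Discussion of the Uniform Resonance Theorem}\label{sec:discussion}

{\sc The global mean frequency as a rotation number:}
\smallskip

Let $M$ be simply connected with $H^*(M;G)=G[c]/(c^{m+1})$ and $\deg c=r$. Thus $n=rm$ and $r\ge2$. Put
\[
N=\begin{cases}n-1&\text{if }m=1,\\ n+r-2&\text{if }m\ge2.\end{cases}
\]
In both cases $n-1\le N\le\frac32n-2$.

We shall define a preorder on the complexes of sheaves on $M$ that have the cohomology of a point. Two commuting operations preserve it. The first, $T_t$, thickens a sheaf by the distance $t$. The second, $S$, is topological and accounts for a shift by $N$ in the homology of path spaces. The preorder is nearly total on the complexes we need (Lemma~\ref{lem:dichotomy}). As for homeomorphisms of the circle, this produces a number $\mu$ such that $T_{k\mu}$ undoes $S^k$ up to a bounded error. We then set $\mal=N/\mu$.

\smallskip
{\sc Sources of the method:}
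\smallskip

Playing a subadditive sequence of critical levels against a superadditive one is the idea of~\cite{HR}, based on the products studied in~\cite{GH}. The plan of proving resonance together with uniform filling for based loops, and then passing to free loops by a local-to-global argument, is that of~\cite{CDZ}, who credit~\cite{OA}. The principle that a bound on spectral norms bounds the lifetime of classes is due to Kislev and Shelukhin~\cite{KiS}. The functor $T_t$ comes from~\cite{GKS,PS}. Lemma~\ref{lem:contract} is in the spirit of Nabutovsky and Rotman~\cite{NR}, who derive short homotopies from the absence of long locally minimal loops.

\smallskip
{\sc What is not proved:}
\smallskip

The factor $26$ is not optimized, and we do not know whether the dependence on $\lambda$ is needed. Theorem~\ref{thm:optimal}(b) is left open in positive characteristic, and Theorem~\ref{thm:coefficients} for $n\le5$. Corollary~\ref{cor:integers} says nothing about the degree $n-1$, which is singled out in~\cite[Remark~3.4]{HR}. Theorem~\ref{thm:equivariant} does not decide whether $\deg/\cri$ converges along the particular sequence of equivariant classes studied in~\cite{Ra}.

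\section{Thickening and path spaces}\label{sec:thickening}

In Sections~\ref{sec:thickening}--\ref{sec:short}, $M$ is simply connected, $G$ is a field, and $c,m,r,N$ are as in Section~\ref{sec:discussion}. Cohomology means sheaf cohomology with coefficients in $G$. It is homotopy invariant, and it agrees with singular cohomology on open subsets of Hilbert manifolds.

Let $\mathcal D$ be the bounded below derived category of sheaves of $G$-vector spaces on $M$. We write $G_A$ for the constant sheaf on a locally closed set $A$, extended by zero. We call $E\in\mathcal D$ \emph{locally constant} if its cohomology sheaves are locally constant; they are then constant. For $q\in M$ we have
\begin{equation}\label{eq:stalk}
\begin{aligned}
\Hom(E,G_q)&=H^0(E_q)^*&&\text{for all }E,\\
\Hom(G_q,E)&\cong H^{-n}(E_q)&&\text{for locally constant }E.
\end{aligned}
\end{equation}

Let $\delta>0$ be small compared with the forward and backward injectivity radii. It may be taken as small as we please. Put $Z=\{(x,y):d(x,y)\le\delta\}$, and let $T:\mathcal D\to\mathcal D$ be convolution with the kernel $G_Z$. Thus
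\[
(TE)_x=R\Gamma\big(\{y:d(x,y)\le\delta\};E\big).
\]
Restriction from $Z$ to the diagonal $\Delta$ gives a natural transformation $\tau:T\to\mathrm{id}$. It is an isomorphism on locally constant complexes, because small balls are contractible. For Riemannian metrics the next lemma is contained in~\cite{GKS,PS}.

\begin{lemma}
The functor $T$ is an equivalence, and $T\tau=\tau T$.
\end{lemma}

\begin{proof}
Let $U=\{(y,z):d(z,y)<\delta\}$. The stalk of the convolution $K=G_Z\circ G_U$ at $(x,z)$ is the compactly supported cohomology of
\[
\{y:d(x,y)\le\delta,\ d(z,y)<\delta\}.
\]
Outside the zero section, the microsupport of $G_Z$ consists of the negative multiples of the differential of $d(x,y)$ along $\partial Z$. That of $G_U$ consists of the positive multiples of the differential of $d(z,y)$ along $\partial U$~\cite[\S5.3]{KS}. Both partial differentials of $d$ are nonzero at these points. So the bounds for the microsupport of inverse images, noncharacteristic tensor products and proper direct images apply~\cite[\S5.4]{KS}.

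They show that a nonzero covector in the microsupport of $K$ over $(x,z)$ requires a point $y$ with $d(x,y)=d(z,y)=\delta$ at which $d(x,\cdot)$ and $d(z,\cdot)$ have positively proportional differentials. The unit speed segments from $x$ and from $z$ to $y$ then have the same final velocity, so $x=z$. Hence $K$ is locally constant on the connected set $(M\times M)\setminus\Delta$. It vanishes where the two balls are disjoint, so it is supported on $\Delta$. There it is the compactly supported cohomology of a bundle of open balls, and $K\cong G_\Delta[-n]$. The same argument with backward balls gives $G_U\circ G_Z\cong G_\Delta[-n]$.

Both $T\tau$ and $\tau T$ come from elements of
\[
\Hom(G_Z\circ G_Z,G_Z)\cong\Hom(G_Z,G_\Delta)=G.
\]
By naturality they induce the same isomorphism $T^2G_M\to TG_M$. So they are equal.
\end{proof}

For $t\in\delta\Z$ put $T_t=T^{t/\delta}$; subscripts of $T$ always lie in $\delta\Z$. We write $\tau$ for each of the induced transformations $T_{t'}\to T_t$, $t'\ge t$. If $E$ is locally constant, then $\tau$ induces isomorphisms
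\begin{equation}\label{eq:invariance}
\Hom(E,T_tE')\cong\Hom(E,E'),\qquad \Hom(T_tE',E)\cong\Hom(E',E).
\end{equation}
In particular $H^*(M;T_tE')\cong H^*(M;E')$.

Fix $p\in M$. Let $P(q,p)$ be the space of $H^1$-paths from $q$ to $p$, and $P^{<t}(q,p)$ the subspace of paths of length less than $t$. For $t=j\delta\ge0$ put
\[
B_t=\{(x_0,\dots,x_j):x_j=p,\ d(x_{i-1},x_i)\le\delta\text{ for all }i\}.
\]
Let $\pi:B_t\to M$ be the first vertex and $B_t(q)=\pi^{-1}(q)$. We regard the elements of $B_t(q)$ as geodesic polygons in $P(q,p)$; they have length at most $t$. By proper base change,
\begin{equation}\label{eq:polygons}
T_tG_p=R\pi_*G_{B_t},\qquad H^*\big((T_tG_p)_q\big)=H^*(B_t(q)).
\end{equation}
Here $\tau$ is the restriction along the inclusion $B_t\subset B_{t'}$ that repeats the last vertex.

\section{Mean critical levels for paths}\label{sec:mean}

Call $J\in\mathcal D$ \emph{pointlike} if $H^0(M;J)\cong G$ and $H^i(M;J)=0$ for $i\ne0$. A morphism between pointlike complexes is \emph{essential} if it is nonzero on $H^0(M;\cdot)$. We write $J\succeq J'$ if there is an essential morphism $J\to J'$. This is a preorder, and it is preserved by every $T_t$. By \eqref{eq:stalk}, $J\succeq G_q$ holds exactly when the generator of $H^0(M;J)$ has nonzero germ at $q$.

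If $m=1$ let $L=G_M$. If $m\ge2$ let $L$ be the cone of $c:G_M[-r]\to G_M$. In both cases the following hold.
\begin{itemize}
\item[(L1)] $H^i(M;L)\cong G$ for $i=0,N+1$, and $H^i(M;L)=0$ otherwise.
\item[(L2)] $\Hom(L,J)\cong H^0(M;J)$ for pointlike $J$.
\item[(L3)] For each $q$ there is a morphism $G_q[-N-1]\to L$ that is an isomorphism on $H^{N+1}(M;\cdot)$.
\end{itemize}
The first two follow from the long exact sequences of the cone, using $r\ge2$. For the third, the top cohomology sheaf of $L$ is $G_M$, in degree $N+1-n$. By \eqref{eq:stalk} the orientation class $G_q[-N-1]\to G_M[n-N-1]$ lifts to $L$.

For pointlike $J$ define $SJ$ by an exact triangle
\begin{equation}\label{eq:S}
L\xrightarrow{\ \sigma\ }J\longrightarrow SJ[-N]\longrightarrow L[1],\qquad\sigma\ne0 .
\end{equation}
By (L1) and (L2), $SJ$ is pointlike and well defined up to isomorphism. An essential morphism $J\to J'$ extends to a morphism of triangles that is the identity on $L$. So $J\succeq J'$ implies $SJ\succeq SJ'$, by the five lemma. Since $T_tL\cong L$, we also have $ST_tJ\cong T_tSJ$.

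Iterating \eqref{eq:S} gives exact triangles
\begin{equation}\label{eq:Lk}
L_k\longrightarrow G_p\xrightarrow{\ \iota\ }J_k\longrightarrow L_k[1],\qquad J_k=S^kG_p[-kN],
\end{equation}
where $L_k$ is an iterated extension of $L,L[-N],\dots,L[-(k-1)N]$. For $k\ge1$ we note:
\begin{itemize}
\item[(L4)] $L_k$ is an iterated extension of complexes $G_M[-i]$ with $0\le i\le kN+1-n$, and the largest value of $i$ occurs once.
\end{itemize}
In particular $L_k$ has no cohomology sheaves in degrees $\ge kN$. Applying $T_t$ to \eqref{eq:Lk} gives exact triangles $L_k\to T_tG_p\to T_tJ_k\to L_k[1]$, compatible with $\tau$.

\begin{lemma}\label{lem:paths}
Let $k\ge0$, $t\ge0$ and $q\in M$.
\begin{itemize}
\item[(i)] In degrees $d<kN$, the map induced by $L_k\to T_tG_p$ on the stalks at $q$ is the restriction $H^d(P(q,p))\to H^d(B_t(q))$.
\item[(ii)] $H^{kN}(P(q,p))\cong G$, and this group restricts nontrivially to $B_t(q)$ if and only if $T_tS^kG_p\succeq G_q$.
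\end{itemize}
\end{lemma}

\begin{proof}
Let $\Pi$ be the derived direct image of the constant sheaf under the fibration $\bigcup_qP(q,p)\to M$. It is locally constant with stalk cohomology $H^*(P(q,p))$. It is pointlike, since the total space is contractible. Restriction to polygons gives essential morphisms $\Pi\to T_tG_p$. They are compatible with $\tau$, because $\Hom(\Pi,G_p)\cong G$ and constants restrict to constants.

By (L4), the morphism $L_k\to G_p$ lifts to $L_k\to\Pi$. By \eqref{eq:invariance}, the composite $L_k\to\Pi\to T_tG_p$ is the morphism in (i). Let $Q$ be the cone of $L_k\to\Pi$. We obtain a morphism of cones $Q\to T_tJ_k$, which is an isomorphism on $H^*(M;\cdot)$. So $H^*(M;Q)$ is $G$, placed in degree $kN$.

The cohomology sheaves of $Q$ are constant, and the lowest nonzero one computes the lowest nonzero group $H^i(M;Q)$. Hence they vanish below degree $kN$, and $H^{kN}(M;Q)\cong H^{kN}(Q_q)$. The vanishing and (L4) give (i). By (L4) again,
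\[
H^{kN}(Q_q)\cong H^{kN}(P(q,p)),\qquad H^{kN}\big((T_tJ_k)_q\big)\cong H^{kN}(B_t(q)).
\]
Thus the restriction in (ii) is identified with $H^{kN}(M;T_tJ_k)\to H^{kN}((T_tJ_k)_q)$.
\end{proof}

Let $\kappa_k(q,p)$ be the critical level of a generator of $H_{kN}(P(q,p))$ for the length filtration. It does not depend on $\delta$, and $\kappa_0(q,p)=d(q,p)$. By Lemma~\ref{lem:paths} and Lemma~\ref{lem:polygon}(i), for $t\ge0$,
\begin{equation}\label{eq:kappa}
t>\kappa_k(q,p)\ \Longrightarrow\ T_tS^kG_p\succeq G_q\ \Longrightarrow\ t\ge\kappa_k(q,p).
\end{equation}

\begin{lemma}\label{lem:dichotomy}
{\sc(Dichotomy Lemma)} Let $J=T_tS^kG_p$ with $t,k\ge0$. For every $q\in M$ we have $J\succeq G_q$ or $G_q\succeq SJ$.
\end{lemma}

\begin{proof}
Suppose that $J\succeq G_q$ fails. Then the generator $s:G_M\to J$ vanishes on a neighborhood of $q$. We claim that $\sigma:L\to J$ vanishes there too. Given this, the morphism in (L3) has zero composite with $\sigma$. By \eqref{eq:S} it lifts to $G_q[-N-1]\to SJ[-N-1]$. The lift is nonzero on $H^{N+1}(M;\cdot)$, so $G_q\succeq SJ$.

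The claim is trivial for $m=1$. Let $m\ge2$. The class $c$ acts on every $E\in\mathcal D$ by a natural morphism $c_E:E\to E[r]$. We first show that $c_J=0$.

For $E=T_tG_p$, the morphism $c_E$ is the direct image of $\pi^*c\in H^r(B_t)$, by the projection formula. It vanishes because $\pi$ is null-homotopic. Next let $E$ be pointlike with $c_E=0$, and put $E'=SE[-N]$. Then $c_{E'}$ has zero composite with $E\to E'$. So it factors through an element of $\Hom(L[1],E'[r])$. This group lies in an exact sequence between $H^{2r-2}(M;E')$ and $H^{r-1}(M;E')$. Both vanish, since $N\ge3r-2$. Thus $c_{SE}=0$. As $J\cong S^kT_tG_p$, induction gives $c_J=0$.

It follows that $J\to L\otimes J$ has a retraction. The composite
\[
L\xrightarrow{\ 1\otimes s\ }L\otimes J\longrightarrow J
\]
extends $s$, so by (L2) it is a nonzero multiple of $\sigma$. It vanishes on every open set on which $s$ vanishes.
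\end{proof}

\begin{proposition}\label{pro:mu}
The limit $\mu=\lim_{k\to\infty}\kappa_k(p,p)/k$ exists, is positive, and does not depend on $p$. For all $p,q\in M$ and $k\ge0$,
\begin{equation}\label{eq:mu}
2k\mu\le\kappa_k(q,p)+\kappa_k(p,q)\le2(k+1)\mu .
\end{equation}
\end{proposition}

\begin{proof}
If $T_tS^kG_x\succeq G_q$ and $T_{t'}S^lG_p\succeq G_x$, then $T_{t+t'}S^{k+l}G_p\succeq G_q$. Since $\delta$ is arbitrary, \eqref{eq:kappa} yields
\[
\kappa_{k+l}(q,p)\le\kappa_k(q,x)+\kappa_l(x,p).
\]
By Fekete's lemma the limit exists and $\kappa_k(p,p)\ge k\mu$. Independence of $p$ and the left inequality in \eqref{eq:mu} follow. The compact set $B_t(p)$ embeds in $M^{t/\delta}$, so it has no cohomology above degree $nt/\delta$. Fixing $\delta$, we get $\mu\ge\delta N/n>0$.

Next we show that
\begin{equation}\label{eq:super}
G_p\succeq T_tS^kG_p\quad\Longrightarrow\quad t\le k\mu .
\end{equation}
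Iterating the relation and applying $S$ gives $SG_p\succeq T_{it}S^{ik+1}G_p$ for all $i\geq1$. If $t>k\mu$, then $it>\kappa_{ik+1}(p,p)$ for large $i$, and so $SG_p\succeq G_p$. This contradicts Lemma~\ref{lem:paths}(ii), because $B_0(p)$ is a point.

The right inequality in \eqref{eq:mu} is trivial if $k=0$ and $p=q$. Otherwise both levels are positive. Let $0\le t<\kappa_k(q,p)$ and $0\le t'<\kappa_k(p,q)$. By \eqref{eq:kappa} and the Dichotomy Lemma,
\[
G_q\succeq T_tS^{k+1}G_p,\qquad G_p\succeq T_{t'}S^{k+1}G_q .
\]
Hence $G_p\succeq T_{t+t'}S^{2k+2}G_p$, and $t+t'\le2(k+1)\mu$ by \eqref{eq:super}. Now let $\delta\to0$.
\end{proof}

We define $\mal=N/\mu$. The case $k=0$ of \eqref{eq:mu} reads
\begin{equation}\label{eq:diam}
d(p,q)+d(q,p)\le2\mu .
\end{equation}

The next two sections use the following choices. Given any real $t\ge0$, put $k=\lfloor t/\mu\rfloor+2$. For small $\delta<\mu$ choose $u,v\in\delta\Z$ with
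\begin{equation}\label{eq:choice}
t<u<(k-1)\mu\le t+\mu,\qquad v>(k+1)\mu,\qquad s:=v-u<\tfrac52\mu .
\end{equation}
By \eqref{eq:mu} we have $u<\kappa_{k-1}(p,p)$ and $v>\kappa_k(p,p)$. So \eqref{eq:kappa} and the Dichotomy Lemma provide essential morphisms
\begin{equation}\label{eq:sandwich}
T_vS^kG_p\xrightarrow{\ \psi\ }G_p\xrightarrow{\ \phi\ }T_uS^kG_p .
\end{equation}

\section{Contraction of short loops}\label{sec:short}

All loops in this section are based at $p$. We write $\gamma\sim_t\gamma'$ if $\gamma$ and $\gamma'$ lie in the same component of $P^{<t}(p,p)$. Concatenation is written as juxtaposition, and $\bar\gamma$ is the reversed path. Put
\[
a=3(1+\lambda)\mu .
\]

\begin{lemma}\label{lem:shorten}
{\sc(Shortening Lemma)} If $\gamma$ has length at most $t$, then $\gamma\sim_{t+a}\gamma'$ for some loop $\gamma'$ of length less than $a$.
\end{lemma}

\begin{proof}
Make the choices \eqref{eq:choice} and \eqref{eq:sandwich}. By Lemma~\ref{lem:polygon} we may assume $\gamma\in B_u(p)$. By \eqref{eq:stalk} and \eqref{eq:polygons}, the essential morphism $e=\psi\circ T_s\phi:T_sG_p\to G_p$ is a linear form on the locally constant functions on $B_s(p)$, with $e(1)\ne0$. Likewise, evaluation at a polygon $\beta\in B_u(p)$ is a morphism $z_\beta:T_uG_p\to G_p$.

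The morphism $\phi z_\beta$ lies in $\Hom(T_uG_p,T_uS^kG_p)\cong\Hom(G_p,S^kG_p)$. Since $\Hom(G_p,G_p[kN])=0$, the triangle \eqref{eq:Lk} embeds this group in
\[
\Hom(G_p,L_k[kN+1])\cong H^{kN+1-n}\big((L_k)_p\big),
\]
which has dimension at most one by (L4). All the $\phi z_\beta$ induce the same nonzero map on $H^0(M;\cdot)$. Hence $\phi z_\beta$ does not depend on $\beta$, and neither does $e\circ T_sz_\beta$.

Now $T_sz_\beta$ is the restriction along the map $B_s\to B_v$, $\xi\mapsto\xi\beta$. Therefore, for each locally constant function $f$ on $B_v(p)$, the number
\begin{equation}\label{eq:average}
e\big(\xi\mapsto f(\xi\beta)\big)
\end{equation}
is independent of $\beta$.

Put $w=t+a-\lambda s$. Then $w>v$, because
\[
v+\lambda s=u+(1+\lambda)s<t+\mu+\tfrac52(1+\lambda)\mu\le t+a .
\]
Let $f$ be the characteristic function of the union of those components of $P^{<w}(p,p)$ that meet $B_s(p)$. For the constant polygon $\beta$ the number \eqref{eq:average} is $e(1)\ne0$. So it is nonzero for $\beta=\gamma$. Hence there are $\xi,\xi'\in B_s(p)$ with $\xi\gamma\sim_w\xi'$. Since $\bar\xi$ has length at most $\lambda s$,
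\[
\gamma\sim_{t+a}\bar\xi\xi\gamma\sim_{t+a}\bar\xi\xi' .
\]
The last loop has length at most $(1+\lambda)s<a$.
\end{proof}

\begin{lemma}\label{lem:contract}
{\sc(Contraction Lemma)} Every loop of length at most $3\mu$ is contractible in $P^{<5a}(p,p)$.
\end{lemma}

\begin{proof}
Let $\Gamma$ be the set of loops of length less than $a$. For $\alpha,\beta\in\Gamma$ use Lemma~\ref{lem:shorten} to choose $\alpha*\beta\in\Gamma$ with $\alpha*\beta\sim_{3a}\alpha\beta$. Then
\begin{equation}\label{eq:assoc}
(\alpha*\beta)*\zeta\ \sim_{4a}\ \alpha\beta\zeta\ \sim_{4a}\ \alpha*(\beta*\zeta).
\end{equation}
Let $\approx$ be the equivalence relation on $\Gamma$ generated by
\[
\alpha\approx\beta\quad\text{and}\quad\alpha*\zeta\approx\beta*\zeta,\qquad
\text{for all }\alpha,\beta,\zeta\in\Gamma\text{ with }\alpha\sim_{4a}\beta .
\]
Equivalent loops are related by $\sim_{5a}$.

Right multiplication by $\zeta'\in\Gamma$ respects $\approx$. Indeed, it takes a generating relation of the first kind to one of the second kind. For a relation of the second kind, \eqref{eq:assoc} gives
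\[
(\alpha*\zeta)*\zeta'\approx\alpha*(\zeta*\zeta')\approx\beta*(\zeta*\zeta')\approx(\beta*\zeta)*\zeta' .
\]
Thus every element of $\Gamma$ acts from the right on the set $\Gamma/\!\approx$.

For each $x\in M$ choose a shortest path $\rho_x$ from $p$ to $x$. Its length is at most $2\mu$, by \eqref{eq:diam}. For sufficiently close points $x,y$ let $[xy]\in\Gamma$ be $\rho_x$, followed by the segment from $x$ to $y$, followed by $\bar\rho_y$. Then $[xx]$ acts trivially. For close points $x,y,z$ we have
\[
(\alpha*[xy])*[yz]\ \sim_{4a}\ \alpha[xy][yz]\ \sim_{3a}\ \alpha[xz]\ \sim_{3a}\ \alpha*[xz].
\]
So acting by $[xy]$ and then by $[yz]$ is the same as acting by $[xz]$. Since $M$ is simply connected, a closed polygon $x_0\dots x_j$ with short sides bounds a disc made of small triangles. Consequently the successive action of $[x_0x_1],\dots,[x_{j-1}x_j]$ is trivial.

Let $\gamma$ have length at most $3\mu$. We may assume that it is such a polygon, with $x_0=x_j=p$. Let $\gamma_i$ be its part from $x_0$ to $x_i$. Then $\gamma_i\bar\rho_{x_i}\in\Gamma$, and
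\[
(\gamma_i\bar\rho_{x_i})*[x_ix_{i+1}]\ \sim_{3a}\ \gamma_{i+1}\bar\rho_{x_{i+1}} .
\]
So the successive action takes the class of the constant loop to the class of $\gamma$. These two classes are therefore equal.
\end{proof}

\section{Proof of the Uniform Resonance Theorem}\label{sec:proof}

\begin{proposition}\label{pro:paths}
Let $M$ be simply connected and $G$-monogenic, and put $b=16(1+\lambda)\mu$. For all $p,q\in M$ and $t\ge0$ the following hold, with $P=P(q,p)$.
\begin{itemize}
\item[(i)] $H^d(P^{<t+b})\to H^d(P^{<t})$ is zero if $d>\mal t+2N$.
\item[(ii)] $H^d(P,P^{<t+b})\to H^d(P,P^{<t})$ is zero if $d\le\mal t+N$.
\end{itemize}
\end{proposition}

\begin{proof}
Make the choices \eqref{eq:choice} and \eqref{eq:sandwich}, and choose $R\in\delta\Z$ with $5a\le R<5a+\mu$. Then
\[
u+R<t+b,\qquad \mal t+N<kN\le\mal t+2N .
\]

\emph{Step 1. For every $\theta:T_sJ_k\to J_k$ there is a scalar $\chi$ with $\theta\tau=\chi\tau$ in $\Hom(T_RJ_k,J_k)$.}

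By \eqref{eq:invariance}, \eqref{eq:stalk} and (L4),
\[
\Hom(T_sG_p,L_k[1])\cong H^{1-n}\big((L_k)_p\big)=0 .
\]
So $\theta\circ T_s\iota=\iota z$ for some $z:T_sG_p\to G_p$. By Lemma~\ref{lem:contract} and Lemma~\ref{lem:polygon}(ii), the set $B_s(p)$ lies in one component of $B_R(p)$. Hence the image of $H^0(B_R(p))\to H^0(B_s(p))$ consists of the constants. This gives $z\tau=\chi\tau$ in $\Hom(T_RG_p,G_p)$, with $\chi=z(1)$.

It follows that $(\theta\tau-\chi\tau)\circ T_R\iota=0$. So $\theta\tau-\chi\tau$ factors through a morphism $L_k[1]\to J_k$. Every such morphism is zero by (L4), since $H^i(M;J_k)=0$ for $i<kN$.

\emph{Step 2. The morphism $\tau:T_{u+R}J_k\to T_uJ_k$ factors through $G_p[-kN]$.}

Apply Step 1 to $\theta=T_{-u}(\phi\psi)[-kN]$. This morphism is nonzero on $H^{kN}(M;\cdot)$, so $\chi\ne0$. Now apply $T_u$ to the identity $\tau=\chi^{-1}\theta\tau$.

\emph{Step 3. Passing to stalks.}

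For $w=u$ and $w=u+R$ we have exact sequences
\[
H^e\big((L_k)_q\big)\to H^e(B_w(q))\to H^e\big((T_wJ_k)_q\big)\to H^{e+1}\big((L_k)_q\big)\to H^{e+1}(B_w(q)).
\]
They are related by $\tau$, which is the identity on the terms involving $L_k$. For $e\ne kN$ it is zero on the middle term, by Step 2. So for $e\ne kN$:
\begin{itemize}
\item the image of $H^e(B_{u+R}(q))\to H^e(B_u(q))$ lies in the image of $H^e((L_k)_q)$;
\item the map $H^{e+1}((L_k)_q)\to H^{e+1}(B_{u+R}(q))$ is injective.
\end{itemize}
By Lemma~\ref{lem:polygon}(i), the inclusion $P^{<t}\subset P^{<t+b}$ factors up to homotopy through $B_u(q)\subset B_{u+R}(q)$.

If $d>kN$, then $H^d((L_k)_q)=0$, and the first statement gives (i). If $d<kN$, take $e=d-1$ and use Lemma~\ref{lem:paths}(i). The second statement shows that $H^d(P)\to H^d(P^{<t+b})$ is injective. So every class in $H^d(P,P^{<t+b})$ is the coboundary of a class in $H^{d-1}(P^{<t+b})$. By the first statement, the restriction of the latter class to $P^{<t}$ extends over $P$. Its coboundary in $H^d(P,P^{<t})$ is therefore zero. This proves (ii).
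\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:resonance}]
Let $N$, $\mu$ and $\mal$ be the numbers attached to the universal cover with the lifted metric. The based loop space $\Omega_qM$, with its length filtration, is a finite disjoint union of path spaces of the cover. So Proposition~\ref{pro:paths} holds for $P=\Omega_qM$, for every $q\in M$.

Put $b'=17(1+\lambda)\mu$. From $n-1\le N\le\frac32n-2$ we get
\begin{equation}\label{eq:constants}
2N+n+1<\mal b',\qquad (n+1)\,\mal b'=17(1+\lambda)(n+1)N\le C .
\end{equation}
Fix $t\ge0$ and put $t_i=t+ib'$ for $0\le i\le n+1$. Choose $\eps>0$ with $2\eps<b'-b$ and $\mal\eps<1$.

Let $V$ be a small ball about $q$, and let $\Lambda_V$ be the space of loops starting in $V$. Conjugation by short segments deforms $\Lambda_V$ into $\Omega_qM$ and adds less than $\eps$ to lengths. Hence the inclusion $(\Lambda_V,\Lambda_V^{<t_i})\subset(\Lambda_V,\Lambda_V^{<t_{i+1}})$ factors up to homotopy through
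\[
\big(\Omega_qM,\Omega_q^{<t_i+\eps}M\big)\subset\big(\Omega_qM,\Omega_q^{<t_i+\eps+b}M\big).
\]

Consider the Leray spectral sequence of the evaluation map $\Lambda^{<t_i}\to M$. Its second page is $H^j(M;\mathcal H_i^e)$, where $\mathcal H^e_i$ is the sheaf associated with $V\mapsto H^e(\Lambda_V^{<t_i})$. It vanishes unless $0\le j\le n$. By Proposition~\ref{pro:paths}(i), the map $\mathcal H^e_{i+1}\to\mathcal H^e_i$ is zero on all stalks if $e>\mal(t_i+\eps)+2N$.

Suppose $d\ge\mal t+C$. By \eqref{eq:constants}, the last condition holds for all $e\ge d-n$ and all $i\le n$. So each map $H^d(\Lambda^{<t_{i+1}})\to H^d(\Lambda^{<t_i})$ raises the Leray filtration by at least one. The composite of these $n+1$ maps is zero. Thus
\begin{equation}\label{eq:high}
H^d(\Lambda^{<t+C/\mal})\to H^d(\Lambda^{<t})\quad\text{is zero if }d\ge\mal t+C .
\end{equation}
The same argument for the pairs $(\Lambda,\Lambda^{<t_i})$, with Proposition~\ref{pro:paths}(ii) and $e\le d$, shows that
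\begin{equation}\label{eq:low}
H^d(\Lambda,\Lambda^{<t+C/\mal})\to H^d(\Lambda,\Lambda^{<t})\quad\text{is zero if }d\le\mal t+1 .
\end{equation}
As $G$ is a field, the dual maps in homology vanish as well.

Let $X$ be a nontrivial homology or cohomology class of degree $d$. By \eqref{eq:high}, $\mal\,\cri(X)\ge d-C$. Now take $t=d/\mal$ in \eqref{eq:low}. It shows that $\Lambda^{<(d+C)/\mal}\subset\Lambda$ induces a surjection on $H_d$ and an injection on $H^d$. So $\mal\,\cri(X)\le d+C$, which proves (a).

Let $Y\in H_d(\Lambda^{<t})$ vanish in $\Lambda$. If $d\ge\mal t+C$, it vanishes in $\Lambda^{<t+C/\mal}$ by \eqref{eq:high}. Otherwise put $t'=t+C/\mal$, so that $d+1\le\mal t'+1$. The image of $Y$ in $H_d(\Lambda^{<t'})$ is the boundary of a class in $H_{d+1}(\Lambda,\Lambda^{<t'})$. By \eqref{eq:low} that class vanishes in $H_{d+1}(\Lambda,\Lambda^{<t'+C/\mal})$. This proves (b).
\end{proof}

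\section{The Optimality Theorem}\label{sec:optimal}

Most of our examples are metrics of the form
\begin{equation}\label{eq:geps}
g_\eps=dh^2+\eps^2g_0 ,
\end{equation}
where $g_0$ is a fixed Riemannian metric and $h$ is a smooth function. The function $h$ is $1$-Lipschitz for $g_\eps$. A fixed compact family of paths in a level set of $h$ has length $O(\eps)$.

We also use the model of $\Lambda M$ from~\cite{VS}. It is obtained from a Sullivan model of $M$ by adding, for each generator $x$, a generator $\bar x$ of degree $\deg x-1$. The map $x\mapsto\bar x$, $\bar x\mapsto0$ extends to a derivation that anticommutes with the differential. The construction is natural. The generators $\bar x$ of a minimal model freely generate $H^*(\Omega M;\Q)$.

\begin{proof}[Proof of Theorem~\ref{thm:optimal}(a)]
The minimal model of $\CP^m$ has generators $x,y$ with $dy=x^{m+1}$. That of $\CP^{m-1}$ has generators $x,z$ with $dz=x^m$. The inclusion is modelled by $y\mapsto xz$.

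The cocycle $\bar x\bar y^k$ on $\Lambda\CP^m$ has degree $2mk+1$ and restricts to $x^k\bar x\bar z^k$. Map the model of $\Lambda\CP^{m-1}$ to its quotient by the ideal $(z,x^m)$. There all coboundaries are multiples of $x^{m-1}\bar x$, so the restriction is nontrivial for $k=m-2$. Hence some nontrivial class $X\in H_*(\Lambda\CP^m;\Q)$ of degree
\[
2m(m-2)+1=\tfrac12n^2-2n+1
\]
comes from $\Lambda\CP^{m-1}$.

Choose $h$ onto $[0,1]$ and vanishing on $\CP^{m-1}$. For the metrics \eqref{eq:geps} we have $\cri(X)=O(\eps)$. Their diameter is at least $1$, so $\mal\le N$ by \eqref{eq:diam}. Thus $\deg X-\mal\,\cri(X)\to\deg X$ as $\eps\to0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:optimal}(b)]
Suppose that $H^*(M;\Q)$ is not generated by one element. Let $M'$ be the complement of the interior of an embedded cube $[0,1]^n\subset M$. Halperin and Lemaire~\cite{HL} proved that under this hypothesis $\pi_*(M')\otimes\Q\to\pi_*(M)\otimes\Q$ is onto. By the Milnor--Moore theorem, so is $H_*(\Omega M';G)\to H_*(\Omega M;G)$.

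The map $H_*(\Omega M;G)\to H_*(\Lambda M;G)$ is nonzero in infinitely many degrees, by an observation of Sullivan. Order the generators of the minimal model by degree. Let $y$ be the first one of odd degree, and let $x_1,\dots,x_j$ be those before it. Then all $\bar x_1\cdots\bar x_j\bar y^k$ are cocycles, and they are nontrivial on $\Omega M$. Consequently some nontrivial class $X\in H_*(\Lambda M;G)$ with $\deg X>C$ comes from $\Lambda M'$.

Let $f:M\to S^n$ be a smooth map of degree one that sends $M'$ to a point. Let $g_1$ be the unit round metric, and give $M$ the metric $f^*g_1+\eps^2g_0$. Then $\cri(X)=O(\eps)$. So property (a) forces $\mal\to\infty$ as $\eps\to0$.

For $x\in[0,1]^{n-1}$ consider the loop that runs along $\{x\}\times[0,1]$ and returns along straight segments through $(0,1)$ and $(0,0)$. The return path lies in the boundary of the cube. These loops form an $(n-1)$-chain $A$ in $\Lambda M$ with $\partial A$ in $\Lambda M'$. The image $f_*A$ is the standard sweepout of $S^n$. It is nontrivial in $H_{n-1}(\Lambda S^n,\Lambda^0S^n;G)$.

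The cycle $\partial A$ has length $O(\eps)$ and bounds in $\Lambda M$. For small $\eps$, property (b) shows that it bounds a chain $A'$ in $\Lambda^{<1}$. By property (a), the cycle $A-A'$ is homologous to a cycle in $\Lambda^{<1}$. Since $f$ is $1$-Lipschitz, $f_*A$ is then homologous to a relative cycle of loops of length less than $1$ on the unit sphere. Such loops retract onto the constant loops, which is a contradiction.
\end{proof}

\section{The Coefficient Theorem and the Equivariant Theorem}\label{sec:examples}

\begin{proof}[Proof of Theorem~\ref{thm:coefficients}]
\emph{The metric.} Write $S^n=(S^2\times D^{n-2})\cup(D^3\times S^{n-3})$. In the second piece take $\ell$ parallel discs $D^3\times\{x_i\}$, and join them by oriented boundary connected sums. Let $A_0$ be the union of the first piece with a tubular neighborhood of the resulting disc, with corners rounded. Then $A_0\simeq S^2\cup_\ell e^3$. Put $\Sigma=\partial A_0$ and write
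\[
S^n=A_0\cup(\Sigma\times[0,1])\cup A_1 .
\]
Since $A_0$ has a spine of codimension at least $3$, the manifolds $A_0$, $A_1$ and $\Sigma$ are simply connected. By Alexander duality and the Mayer--Vietoris sequence, their reduced integral homology groups are finite $\ell$-groups, except for $H_{n-1}(\Sigma)=\Z$.

Let $h$ be smooth, equal to $i$ on $A_i$, and a strictly increasing function of the collar coordinate in between. Use the metric \eqref{eq:geps}, and fix $q\in A_0$ and $p\in A_1$. Here $N=n-1$ and $\kappa_1(q,p)=\kappa_1(p,q)$. So \eqref{eq:mu} gives, for every field,
\begin{equation}\label{eq:kappaone}
\tfrac12\kappa_1(q,p)\le\mu\le\kappa_1(q,p).
\end{equation}

\emph{Characteristic different from $\ell$.} Apply Serre's Hurewicz theorem modulo finite $\ell$-groups~\cite{Se}. It shows that the groups $\pi_{n-1}(A_i)$ are finite $\ell$-groups, and that there is a map $S^{n-1}\to\Sigma$ whose degree is a power of $\ell$. Passing to a multiple, we get a smooth map $\varphi:S^{n-1}\to\Sigma$ of degree $\ell^j$ that is null-homotopic in both $A_0$ and $A_1$.

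For $x\in S^{n-1}$, go from $q$ to $\varphi(x)$ along a smooth null-homotopy in $A_0$. Then cross the collar, and go to $p$ along a smooth null-homotopy in $A_1$. These paths have length at most $1+O(\eps)$. Together they define a map $S^n\to S^n$ of degree $\pm\ell^j$. So they represent $\pm\ell^j$ times the generator of $H_{n-1}(P(q,p);\Z)$. Hence $\mu\le1+O(\eps)$, uniformly over all fields of characteristic different from $\ell$.

\emph{Characteristic $\ell$.} We show that $\kappa_1(q,p)\ge3$. Put $Y=P^{<3}(q,p)$, $V_0=\{h<1\}$ and $V_1=\{h>0\}$. A path in $Y$ cannot return to $A_0$ after it has reached $A_1$. So the times $w$ with
\[
\gamma([0,w])\subset V_0,\qquad\gamma([w,1])\subset V_1
\]
form a nonempty interval. The condition is open in $\gamma$, so a partition of unity gives a continuous choice $w(\gamma)$. Define $\rho:Y\to V_0\cap V_1\simeq\Sigma$ by $\rho(\gamma)=\gamma(w(\gamma))$. As a map into $V_0$ it is null-homotopic.

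Reparametrize so that $w(\gamma)=\frac12$. Evaluation of paths then maps the suspension of $Y$ to $S^n$, with one cone going to $V_0$ and the other to $V_1$. The generator of $H^{n-1}(P(q,p))$ is the loop suspension of the generator of $H^n(S^n)$. By naturality of the Mayer--Vietoris sequence, its restriction to $Y$ is $\pm\rho^*\omega$, where $\omega$ generates $H^{n-1}(\Sigma)$.

Since $\operatorname{char}G=\ell$, there is a nonzero class $\alpha\in H^2(V_0;G)$. Its restriction to $\Sigma$ is nonzero, because $H^2(S^n)=0$. By Poincar\'e duality, $\omega=\alpha|_\Sigma\cup\beta$ for some $\beta$. But $\rho^*\alpha=0$, so $\rho^*\omega=0$. Thus $\kappa_1(q,p)\ge3$, and $\mu\ge\frac32$ by \eqref{eq:kappaone}.

As $\mal=(n-1)/\mu$, the theorem follows for small $\eps$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:integers}]
Take $\eta<\frac13$, so that $\mal_{g,\F_\ell}<\mal_{g,\Q}$. In infinitely many degrees $d$ the group $H_d(\Lambda S^n;\Z)$ is infinite cyclic~\cite[Lemma~5.4]{HR}. Let $X$ be a generator. Its reduction modulo $\ell$ is nontrivial, so $\cri(X)\ge(d-C)/\mal_{g,\F_\ell}$. Clearing denominators in a rational cycle gives $j\ne0$ with $\cri(jX)\le(d+C+1)/\mal_{g,\Q}$.

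Thus $\cri(jX)<\cri(X)$ for large $d$, and $\deg/\cri$ has no limit. The Interval Theorem of~\cite{HR} then gives $\mu^-\ne\mu^+$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:equivariant}]
Coefficients are rational. The critical level of an equivariant class is defined with the pairs $(\Lambda^{<t},\Lambda^0)$. In \eqref{eq:geps} let $g_0$ be the unit round metric and $h=x_0$ the height function. This gives the ellipsoid with semiaxes $\sqrt{1+\eps^2},\eps,\dots,\eps$. Its diameter is at least $2$, so $\mal\le(n-1)/2$ by \eqref{eq:diam}.

Let $\Delta:H_d(\Lambda)\to H_{d+1}(\Lambda)$ be the operator induced by the circle action. By~\cite[Lemma~5.5]{HR} there are classes $X$ of arbitrarily large degree with $\Delta X\ne0$. Let $Y$ be the image of such a class, of degree greater than $n$, in $H^{S^1}_*(\Lambda,\Lambda^0)$. The transfer takes $Y$ to $\Delta X$ and preserves the filtration. So $Y\ne0$ and
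\[
\cri(\Delta X)\le\cri(Y)\le\cri(X).
\]
By Theorem~\ref{thm:resonance}, $\deg Y/\cri(Y)\to\mal$ along these classes.

For a second sequence, let $\Lambda'$ be the free loop space of the unit sphere $S^{n-1}$, with constant loops $\Lambda'_0$. Write $H^*(BS^1)=\Q[\upsilon]$. Since $S^{n-1}$ is simply connected, Goodwillie's theorem~\cite{Go} says that restriction to one constant loop is an isomorphism $\upsilon^{-1}H^*_{S^1}(\Lambda')\to\Q[\upsilon,\upsilon^{-1}]$. The module $H^*_{S^1}(\Lambda'_0)=H^*(S^{n-1})\otimes\Q[\upsilon]$ has no $\upsilon$-torsion. So the image of $H^*_{S^1}(\Lambda')$ in it is $\Q[\upsilon]$. Dually, there are classes
\[
z_k\in H^{S^1}_{n+2k}(\Lambda',\Lambda'_0)\qquad\text{with}\qquad\partial z_k=[S^{n-1}]\times[\CP^k].
\]
The $j$-fold great circles of $S^{n-1}$ have index $(2j-1)(n-2)\ge j$. By Morse theory, $z_k$ is represented by loops of length at most $2\pi(n+2k)$.

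The map $(\vartheta,x)\mapsto(\cos\vartheta,x\sin\vartheta)$ induces an equivariant map $\Phi:[0,\pi]\times\Lambda'\to\Lambda$. It multiplies lengths by at most $\eps$, and it sends $\{0,\pi\}\times\Lambda'$ and $[0,\pi]\times\Lambda_0'$ into $\Lambda^0$. Put
\[
Y_k=\Phi_*([0,\pi]\times z_k)\in H^{S^1}_{n+2k+1}(\Lambda,\Lambda^0).
\]
Modulo classes carried by the two poles, $\partial Y_k=\pm[S^n]\times[\CP^k]$. Hence $Y_k\ne0$, and $\deg Y_k/\cri(Y_k)\ge1/(2\pi\eps)$. This exceeds $(n-1)/2\geq\mal$ once $\eps<1/(\pi(n-1))$.
\end{proof}

\section{Appendix A}\label{sec:appendix}

We record the finite-dimensional approximation used above; compare~\cite[\S16]{Mi}. A polygon in $B_t(q)$ is parametrized so that all its sides take the same time.

\begin{lemma}\label{lem:polygon}
For $t=j\delta>0$ there is a continuous map $r_t:P^{<t}(q,p)\to B_t(q)$ with the following properties.
\begin{itemize}
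\item[(i)] There is a homotopy from the inclusion $P^{<t}(q,p)\subset P(q,p)$ to $r_t$ during which no path exceeds its initial length.
\item[(ii)] If $s<t$ and $\beta\in B_s(q)$, then $\beta$ and $r_t(\beta)$ are joined by a path in $B_t(q)$.
\end{itemize}
\end{lemma}

\begin{proof}
For $\gamma\in P^{<t}(q,p)$ the function
\[
w\longmapsto\operatorname{length}(\gamma|_{[0,w]})+w\,\big(t-\operatorname{length}(\gamma)\big)
\]
increases strictly from $0$ to $t$. Subdivide $\gamma$ where this function takes the values $i\delta$. The subdivision depends continuously on $\gamma$, and its arcs are shorter than $\delta$. Let $r_t(\gamma)$ be the polygon with these vertices.

For (i), replace a growing initial part of each arc by the minimal segment, and then adjust the parametrization. For (ii), both polygons arise from subdivisions of $\beta$ into $j$ arcs of length at most $\delta$. Interpolate linearly between the arclength coordinates of the subdivision points.
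\end{proof}

The same construction applies to free loops, with $\delta=t/j$ for large $j$. It deforms $\Lambda^{<t}$, within itself, into a set of polygons of speed less than $t$. Their energy is less than $t^2$. Conversely, a loop of energy less than $t^2$ has length less than $t$. So the length and the square root of the energy define the same critical levels.

\end{document}
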